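\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\kc}{k^\circ}
\newcommand{\kt}{\widetilde k}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fC}{\mathfrak C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Sym}{Sym}
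\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spc}{sp}

\begin{document}
\title{Non-archimedean analytic Chow varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a proper rigid analytic space with projective reduction over an algebraically closed non-archimedean field of characteristic zero. We prove that the effective cycles of given dimension and degree on $X$ are parametrized by a proper rigid analytic space, which again has projective reduction. The space $X$ need not be algebraic, and the residue characteristic is arbitrary. The construction rests on an integrality theorem for traces of differential forms and on a residue theorem on the formal model. As applications, we obtain non-archimedean versions of Varouchas' theorem on images of K\"ahler spaces and of Campana's algebraicity criterion.
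\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero, complete for a non-trivial non-archimedean absolute value, such as $\mathbb C_p$. A proper rigid analytic space $X$ over $k$ has \emph{projective reduction} if it admits a formal model whose special fiber is projective. No ample line bundle is required to lift, and $X$ may carry no non-constant meromorphic function. This condition was studied by Li \cite{Li}, and Hansen--Li \cite{HL} and Scholze \cite{Sch} proposed it as an analogue of the K\"ahler condition. For cohomology the analogy is imperfect: Hodge symmetry fails \cite{Pet}, and formality is an open question \cite{PZ}. We are concerned here with the geometric side of the analogy, namely with the existence of a space of cycles on $X$.

For complex spaces, the cycle space was constructed by Barlet \cite{Bar}. On a compact K\"ahler space its connected components are compact, by work of Lieberman \cite{Lie} and Fujiki \cite{Fuj}, and Varouchas \cite{Var} showed that they inherit K\"ahler metrics in a suitable sense. These results are basic tools in the classification of compact K\"ahler spaces. In non-archimedean geometry, Conrad and Gabber \cite{CG} represented the Hilbert functor, Yu \cite{Yu} proved a Gromov compactness theorem for stable maps, and Li \cite{Li} proved a properness theorem for the Picard functor under the hypothesis of projective reduction. As far as we know, no space of cycles of arbitrary dimension has been constructed for non-algebraic rigid spaces.

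Fix a formal model $\fX$ of $X$ and a projective embedding of its special fiber. The \emph{degree} of a cycle on $X$ is the degree of its specialization. A \emph{family of $r$-cycles} over a normal space $S$ is an effective cycle $\cZ$ on $S\times X$ whose components are equidimensional of relative dimension $r$. It has a well defined fiber $\cZ_s$ at every point of $S$ (Proposition~\ref{prop:fibers}). Our main result is the following.

\begin{thmintro}[Theorem \ref{thm:chow}]\label{intro:chow}
Let $X$ be a proper rigid space with projective reduction, and let $r\ge0$ and $d\ge1$. There is a unique seminormal rigid space $\Chow_{r,d}(X)$ whose points are the effective $r$-cycles of degree $d$ on $X$ and such that, for every normal rigid space $S$, the rule $\cZ\mapsto(s\mapsto\cZ_s)$ identifies families of $r$-cycles of degree $d$ over $S$ with morphisms $S\to\Chow_{r,d}(X)$. The space $\Chow_{r,d}(X)$ is proper and has projective reduction.
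\end{thmintro}

The difficulty is that a cycle on $X$ has no Chow form. The linear projections of the special fiber lift to $\fX$ only locally, and the lifts disagree on overlaps. In each chart a cycle is described by infinitely many Taylor coefficients of symmetric functions, and one must show that finitely many of them control the others. To obtain a proper space, this control has to be uniform over all cycles whose specialization avoids a given linear subspace.

Following Barlet \cite{Bar} and Ang\'eniol \cite{Ang}, we record the traces of differential forms along with the symmetric functions. We show that these traces are integral (Proposition~\ref{prop:traces}) and that they satisfy a residue theorem on the formal model (Proposition~\ref{prop:residue}). It follows that each Taylor coefficient of high order is a power series of small norm in all the coefficients, and the contraction principle leaves finitely many parameters. In residue characteristic $p$, passing from traces to symmetric functions introduces the denominator $d!$. This is harmless because the norms in question tend to zero.

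We give two applications. The first is an analogue of Varouchas' theorem on equidimensional images of K\"ahler spaces \cite{Var}.

\begin{thmintro}[Corollary \ref{cor:images}]
Let $f\colon X\to Y$ be a surjective morphism of irreducible proper rigid spaces, all of whose fibers have the same dimension. If $X$ has projective reduction and $Y$ is normal, then $Y$ has projective reduction.
\end{thmintro}

The second is an analogue of Campana's criterion \cite{Cam81}. Recall that an irreducible proper space $X$ is \emph{Moishezon} if it carries $\dim X$ algebraically independent meromorphic functions.

\begin{thmintro}[Theorem \ref{thm:campana}]
An irreducible proper rigid space with projective reduction is Moishezon if and only if any two general points are joined by a chain of proper curves.
\end{thmintro}

The proof of Theorem~\ref{intro:chow} uses both the characteristic of $k$ and the projectivity of the reduction. We do not treat ground fields of positive characteristic, or spaces without projective reduction.

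\medskip
\noindent\textbf{Notation and conventions.}
We write $\kc$ for the valuation ring of $k$ and $\kt$ for its residue field. For an affinoid algebra $A$, we write $A^\circ$ and $A^{\circ\circ}$ for the power-bounded and the topologically nilpotent elements, and $\widetilde A=A^\circ/A^{\circ\circ}$. Points of rigid spaces are $k$-points, and $\bD^r$ is the closed unit polydisc. Formal schemes are admissible over $\kc$. Differential forms are always continuous.

Irreducible spaces are understood to be reduced; see \cite{Con} for irreducible components and normalization. All cycles are effective, and $|Z|$ is the support of $Z$. A cycle is \emph{integral} if it has one component, with multiplicity one. We freely use Kiehl's finiteness theorem \cite{Kie}, its standard consequences (closedness of proper images, Stein factorization, GAGA), and the upper semicontinuity of fiber dimension \cite{Duc}.

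\section{Preliminaries on formal models and cycles}

\subsection{Formal models}

We use the following facts.

\begin{enumerate}
\item[(P1)] The specialization map $\spc$, from the generic fiber of a formal scheme to the closed points of its special fiber, is surjective. A closed analytic subspace of the generic fiber has a unique flat closure. If the subspace has pure dimension $r$, so does the special fiber of its closure. A formal scheme is proper if and only if its generic fiber is proper \cite{Tem}.

\item[(P2)] If $A$ is a reduced affinoid algebra, then $\Spf A^\circ$ is a formal model of $\Sp A$ with special fiber $\Spec\widetilde A$, and its formation commutes with formal localization. A finite homomorphism $A\to A'$ induces a finite homomorphism $\widetilde A\to\widetilde{A'}$. See \cite[\S\S 6.3.5, 6.4.3, 7.2.6]{BGR}.

\item[(P3)] Let $\fW\to\fS$ be a morphism of quasi-compact formal schemes whose generic fiber has relative dimension at most $r$. After an admissible blow-up of $\fS$, the strict transform of $\fW$ has relative dimension at most $r$ \cite[Theorem 4.1 and \S 5]{BL}.
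\end{enumerate}

Let $A$ be a reduced affinoid algebra with normalization $A^\nu$. Since $k$ is algebraically closed of characteristic zero, the \emph{seminormalization} $A^{\rm sn}$ consists of the elements of $A^\nu$ that are constant on the fibers of $\Sp A^\nu\to\Sp A$. It is the equalizer of $A^\nu\rightrightarrows(A^\nu\otimes_AA^\nu)_{\rm red}$, so it commutes with affinoid localization. The map $\Sp A^{\rm sn}\to\Sp A$ is finite and bijective. A morphism from a normal space $S$ to $\Sp A$ lifts uniquely to $\Sp A^{\rm sn}$, because a reduced space that is finite and bijective over $S$ is isomorphic to $S$.

\subsection{Branched coverings}

Let $\Sym^d\bA^m$ be the symmetric power of affine space over $\mathbb Q$, with coordinates $y_1,\dots,y_m$ on $\bA^m$. Its coordinate ring is generated by the power sums of the monomials $y^\alpha$ with $|\alpha|\le d$.

Let $R$ be a normal domain containing $\mathbb Q$, with fraction field $F$. An $R$-point of $\Sym^d\bA^m$ is a Galois-stable multiset of $d$ points of $\overline F^m$ whose coordinates are integral over $R$. Equivalently, it is a cycle $\sum n_WW$ on $\bA^m_R$ of total degree $d$ whose components are finite and surjective over $\Spec R$. We call it a \emph{covering of degree $d$} over $R$. A function $f$ on its support has a characteristic polynomial $\chi_f\in R[T]$, monic of degree $d$.

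Coverings can be pulled back along any homomorphism $R\to R'$ of normal domains, compatibly with sums and characteristic polynomials. The support of the pullback is the inverse image of the support. To see this, pass to the integral closure of $R$ in $\overline F$, over which the covering becomes a sum of sections.

Our main example is $R=A\langle x\rangle=A\langle x_1,\dots,x_r\rangle$, where $A$ is a normal affinoid domain. Set $S=\Sp A$. A covering $\cZ$ is then an analytic cycle on $S\times\bD^r\times\bA^m$ which is finite over $S\times\bD^r$. For $s\in S$, its pullback $\cZ_s$ is a covering over $k\langle x\rangle$.

\begin{lem}\label{lem:general}
Let $\cZ=\sum n_WW$ be a covering over $A\langle x\rangle$. For $s$ in a dense Zariski open subset of $S$, the fibers $W_s$ have no component in common and $\cZ_s=\sum n_W(W_s)_{\rm red}$.
\end{lem}

\begin{proof}
Choose a linear form $\ell$ in $y$ that separates the geometric points of the covering $\sum W$ over $F$. The discriminant $\delta\in A\langle x\rangle$ of its characteristic polynomial is non-zero. The conclusion holds whenever $\delta(s,\cdot)\ne0$.
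\end{proof}

\subsection{Frames and Chow forms}

From now on $X$ is a proper rigid space with a formal model $\fX$ and a closed immersion $\fX_{\kt}\hookrightarrow\bP^n_{\kt}$. By finite presentation, it extends to a closed immersion
\[ \fX\otimes\kc/\pi\hookrightarrow\bP^n_{\kc/\pi} \]
for some $\pi$ with $0<|\pi|<1$. We fix these data and an integer $r\ge0$. We may assume $n>r$, and we set $m=n-r$.

\begin{defin}
Let $u_0,\dots,u_n$ be a basis of linear forms over $\kc$. For $0\le i\le r$, let $\fU_i\subset\fX$ be the affine open subscheme $\{u_i\ne0\}$, with generic fiber $U_i$. A \emph{frame} $u$ consists of such a basis together with functions
\[ x^{(i)}_j\quad(0\le j\le r,\ j\ne i),\qquad y^{(i)}_l\quad(1\le l\le m) \]
on each $\fU_i$ that reduce modulo $\pi$ to $u_j/u_i$ and $u_{r+l}/u_i$. Set $\fU=\bigcup\fU_i$ and $U=\bigcup U_i$. A cycle on $X$ is \emph{adapted} to $u$ if it is supported in $U$. A cycle on $S\times X$ is adapted to $u$ if it is supported in $S\times U$.
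\end{defin}

The functions $(x^{(i)},y^{(i)})$ embed $\fU_i$ as a closed formal subscheme of $\widehat\bA^r\times\widehat\bA^m$. When a chart is fixed we drop the superscript and number the $x$-coordinates from $1$ to $r$. A cycle on $X$ is adapted if and only if its specialization avoids the \emph{center} $\{u_0=\dots=u_r=0\}\subset\bP^n_{\kt}$. In particular, every $r$-cycle is adapted to some frame.

\begin{lem}\label{lem:finite}
Let $S=\Sp A$ be reduced and let $\fS=\Spf A^\circ$. Let $W\subset S\times U$ be a reduced closed analytic subspace, with flat closure $\fW\subset\fS\times\fU$. Then $W$ is a closed analytic subspace of $S\times X$ if and only if every $\fW\cap(\fS\times\fU_i)$ is finite over $\fS\times\widehat\bA^r$ via $x^{(i)}$.
\end{lem}

\begin{proof}
Modulo $\pi$, the maps $x^{(i)}$ glue to the linear projection $\fU\to\bP^r$, which is affine. Finiteness can be checked modulo $\pi$. The second condition is therefore equivalent to the properness of $\fW$ over $\fS$, which implies that $\fW$ is closed in $\fS\times\fX$. Conversely, if $W$ is closed in $S\times X$, its flat closure in $\fS\times\fX$ is proper over $\fS$ and lies in $\fS\times\fU$ by (P1).
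\end{proof}

For an integral $r$-cycle $Z$, let $\spc(Z)$ be the cycle of the special fiber of its flat closure $\mathfrak Z$. Extend $\spc$ additively and set $\deg Z=\deg\spc(Z)$.

If $Z$ is adapted, Lemma~\ref{lem:finite} shows that $Z\cap U_i$ is a covering over $k\langle x\rangle$. For $Z$ integral, $\cO(\mathfrak Z\cap\fU_i)$ is finite over $\kc\langle x\rangle$ and flat over $\kc$. It therefore becomes free over the Gauss valuation ring, which is the local ring of $\kc\langle x\rangle$ at the generic point of the special fiber. It follows, for every adapted $Z$, that the covering $Z\cap U_i$ has degree $\deg Z$ and that
\begin{equation}\label{eq:reduction}
\chi_{f,Z}\in\kc\langle x\rangle[T]\quad\text{reduces to}\quad\chi_{\widetilde f,\spc(Z)}\in\kt[x][T]\qquad\text{for }f\in\cO(\fU_i).
\end{equation}

An $r$-cycle $c$ of degree $d$ on $\bP^n_{\kt}$ has a Chow form $F_c(v_0,\dots,v_r)$, defined up to a scalar \cite[\S I.3]{Kol}. It is homogeneous of degree $d$ in each of the linear forms $v_i$, and it vanishes exactly when these have a common zero on $|c|$. If $c$ avoids the center of $u$, the classical Poisson formula reads
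\begin{equation}\label{eq:poisson}
\frac{F_c(\ell,u_1-b_1u_0,\dots,u_r-b_ru_0)}{F_c(u_0,\dots,u_r)}=\Nm_c(\ell/u_0)(b)
\end{equation}
for every linear form $\ell$ and every $b\in\kt^r$. The same formula holds in the other charts.

\section{Traces of differential forms}

\subsection{Integrality}

Derivatives of integral elements need not be integral. For instance, if $y^p=x$, then $\partial y/\partial x=y/(px)$. Traces of differential forms are nevertheless integral. This follows from a matrix formula which is a case of the Hochschild description of traces; see \cite{Ang,Lip}. We include a proof.

Let $F$ be a field of characteristic zero with derivations $\partial_1,\dots,\partial_q$. They extend uniquely to $\overline F$, and we apply them to matrices entrywise.

\begin{lem}\label{lem:matrix}
Let $M_0,\dots,M_q$ be commuting $d\times d$ matrices over $F$, with joint eigenvalues $(\lambda^a_0,\dots,\lambda^a_q)$ for $1\le a\le d$. Then
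\[ \sum_{\sigma\in S_q}\sgn(\sigma)\tr\big(M_0\,\partial_1(M_{\sigma(1)})\cdots\partial_q(M_{\sigma(q)})\big)=\sum_{a=1}^d\lambda^a_0\det(\partial_j\lambda^a_i)_{1\le i,j\le q}. \]
\end{lem}

\begin{proof}
The formula is clear for upper triangular matrices. It is thus enough to show that the left side is invariant under simultaneous conjugation by $g\in\mathrm{GL}_d(\overline F)$.

Let $B$ be the commutative $\mathbb Q$-algebra generated by the $M_i$. Each $\partial_j$ is a Hochschild $1$-cocycle of $B$ with values in the matrix algebra over $\overline F$. Since
\[ g^{-1}\partial_j(gMg^{-1})g=\partial_jM+[g^{-1}\partial_jg,M], \]
conjugation changes $\partial_j$ by a coboundary. It therefore changes $\partial_1\cup\dots\cup\partial_q$ by a coboundary $\delta b$. When we antisymmetrize $\delta b(M_1,\dots,M_q)$, the terms containing a product $M_iM_j$ as an argument of $b$ cancel. What remains is a sum of commutators $[M_i,N_i]$. Finally $\tr(M_0[M_i,N_i])=0$, because $M_0$ commutes with $M_i$.
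\end{proof}

\begin{cor}\label{cor:valuation}
Let $V\subset F$ be a valuation ring with fraction field $F$, stable under the $\partial_j$. Let $\{y^1,\dots,y^d\}$ be a Galois-stable multiset in $\overline F^m$ whose coordinates are integral over $V$, and let $f_0,\dots,f_q\in V[y]$. Then
\begin{equation}\label{eq:trace}
\sum_{a=1}^df_0(y^a)\det\big(\partial_j(f_i(y^a))\big)_{1\le i,j\le q}
\end{equation}
belongs to $V$. If $V$ contains $\mathbb Q$ and the $\partial_j$ preserve its maximal ideal, the formation of \eqref{eq:trace} commutes with passage to the residue field.
\end{cor}

\begin{proof}
We may assume that the multiset is one Galois orbit. The algebra $V[y^1]$ is finite and torsion-free over $V$, hence free. Multiplication by the coordinates gives commuting matrices over $V$ whose joint spectrum is the given multiset. Lemma~\ref{lem:matrix} proves the first claim. If $V\supset\mathbb Q$, the joint spectrum of the reduced matrices is the reduced multiset, as one sees by comparing power sums. Applying the lemma over the residue field proves the second claim.
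\end{proof}

Let $R$ be a normal noetherian domain with fraction field $F$, stable under the $\partial_j$. Let $F'/F$ be finite and let $f_0,\dots,f_q\in F'$ be integral over $R$. Applying the corollary to the localizations of $R$ at primes of height one gives
\begin{equation}\label{eq:normal}
\Tr_{F'/F}\big(f_0\det(\partial_jf_i)\big)\in R.
\end{equation}

\begin{defin}
Let $A$ be a normal affinoid domain, and let $R$ be $A\langle x\rangle$ or the Laurent localization in which some of the $x_j$ are inverted. Let $\cZ=\sum n_WW$ be a covering over $R$, and let $F_W$ be the function field of $W$. For a relative $r$-form $\varphi$ on $|\cZ|$ over $\Sp A$, we set
\[ \Tr_\cZ(\varphi)=\sum_Wn_W\Tr_{F_W/F}(\varphi/dx),\qquad dx=dx_1\wedge\dots\wedge dx_r. \]
\end{defin}

By \eqref{eq:normal}, applied with $\partial_j=\partial/\partial x_j$, this trace lies in $R$. It is an $R$-linear map on a finite $R$-module, so it is continuous. A \emph{monomial form} is a form $y^\alpha\omega$, where $\omega$ is a wedge product of $r$ of the differentials $dx_j,dy_l$.

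\begin{lem}\label{lem:gauss}
Let $v$ be a valuation of $\Frac A$, of arbitrary rank, which is non-negative on $A^{\circ\circ}$. The formula $v(\sum a_\beta x^\beta)=\min_\beta v(a_\beta)$ defines a valuation of $\Frac A\langle x\rangle$, and $v(\partial_jf)\ge v(f)$ for all $f$ in this field.
\end{lem}

\begin{proof}
The ideal of $A$ generated by the $a_\beta$ is closed and is generated by finitely many of them. By the open mapping theorem, almost all $a_\beta$ are combinations of these generators with coefficients in $A^{\circ\circ}$. Hence the minimum exists. It is multiplicative because power series over the residue field of $v$ form a domain. The inequality is clear for series and extends to quotients.
\end{proof}

\begin{prop}\label{prop:traces}
Let $\cZ$ be a covering over $A\langle x\rangle$ and let $\varphi$ be a monomial form.
\begin{enumerate}
\item For every $s\in\Sp A$ we have $\Tr_\cZ(\varphi)(s,\cdot)=\Tr_{\cZ_s}(\varphi)$.
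\item Let $A_1\subset A$ be the ring generated by $\kc$, by $A^{\circ\circ}$ and by the Taylor coefficients of $\chi_{y_1},\dots,\chi_{y_m}$. The Taylor coefficients of $\Tr_\cZ(\varphi)$ are integral over $A_1$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), choose a valuation of $\Frac A$ which is non-negative on $A$ and centered at $s$. Extend it by Lemma~\ref{lem:gauss}. The resulting valuation ring contains $A\langle x\rangle$, and its center is the kernel of evaluation at $s$. Its residue field is thus an extension of $\Frac k\langle x\rangle$, compatibly with the derivations. The second part of Corollary~\ref{cor:valuation} applies.

For (2), let $v$ be a valuation of $\Frac A$ which is non-negative on $A_1$, and extend it in the same way. The $y_l$ are integral over its valuation ring, so $v(\Tr_\cZ\varphi)\ge0$ by Corollary~\ref{cor:valuation}. The Taylor coefficients therefore belong to every valuation ring of $\Frac A$ containing $A_1$.
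\end{proof}

\subsection{The residue theorem}

Fix a frame and assume $r\ge1$. Set
\[ \fU_*=\fU_0\cap\dots\cap\fU_r,\qquad\fU_{\hat\imath}=\bigcap_{j\ne i}\fU_j. \]
In each chart, $\fU_*$ is the locus where all the $x$-coordinates are invertible. Let $Z$ be an adapted $r$-cycle and let $\psi\in\Omega^r(\fU_*)$. We define $\Res_Z^{(i)}(\psi)\in k$ as the coefficient of $(x_1\cdots x_r)^{-1}$ in the Laurent series $\Tr_Z(\psi)$, computed in the $i$-th chart.

\begin{prop}\label{prop:residue}
Up to sign, $\Res_Z^{(i)}$ does not depend on $i$. It vanishes on the image of $\Omega^r(\fU_{\hat\imath})$ for every $i$.
\end{prop}

\begin{proof}
An invertible monomial change of the coordinates $x$ changes the residue at most by a sign. The coordinates of two charts are congruent modulo $\pi$ after such a change. For the first claim it is therefore enough to compare $x$ with $x'=(x_j(1+\pi g_j))_j$, where $g_j\in\cO(\fU_*)$.

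Let $Z'$ be an irreducible component of the restriction of $Z$ to the generic fiber of $\fU_*$. Let $\tau$ be the coordinate of $\bD^1$, and set $z_j=x_j(1+\tau\pi g_j)$. The map
\[ (\tau,z)\colon\bD^1\times Z'\longrightarrow\Sp R,\qquad R=k\langle\tau,z_1^{\pm1},\dots,z_r^{\pm1}\rangle, \]
is finite, because the map of flat closures is finite modulo $\pi$. Over the function field of the source, write the pullback of $\psi$ as
\[ a\,dz_1\wedge\dots\wedge dz_r+\sum_jb_j\,d\tau\wedge dz_1\wedge\dots\wedge\widehat{dz_j}\wedge\dots\wedge dz_r. \]
Apply \eqref{eq:normal} to each set of $r$ derivations among $\partial_\tau,\partial_{z_1},\dots,\partial_{z_r}$. This shows that the traces of $a$ and of the $b_j$ lie in $R$. The form is closed, since it is pulled back from the $r$-dimensional space $Z'$. Traces commute with derivations, so
\[ \partial_\tau\Tr(a)=\sum_j\pm\,\partial_{z_j}\Tr(b_j). \]
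The coefficient of $(z_1\cdots z_r)^{-1}$ in $\Tr(a)$ is thus independent of $\tau$.

The fibers over $\tau=0$ and $\tau=1$ are copies of the reduced space $Z'$. Hence $(\tau,z)$ is \'etale over the generic points of these two divisors, and $\Tr(a)$ specializes to the traces of $\psi$ with respect to $x$ and $x'$. This proves the first claim.

For the second claim, compute the residue in a chart $j\ne i$. There $\fU_{\hat\imath}$ is the locus where all the $x$-coordinates other than $x^{(j)}_i$ are invertible. The trace of a form on $\fU_{\hat\imath}$ contains no negative power of $x_i^{(j)}$, so its residue is zero.
\end{proof}

\section{Families of cycles}

\begin{defin}
Let $S$ be a normal rigid space. A \emph{family of $r$-cycles} on $X$ over $S$ is a locally finite effective cycle $\cZ=\sum n_WW$ on $S\times X$ such that each $W$ maps onto a connected component of $S$, with all fibers of dimension $r$.
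\end{defin}

\begin{lem}\label{lem:locally-adapted}
For every family $\cZ$ over $S$ there is an admissible covering of $S$ by connected affinoids, over each of which $\cZ$ is adapted to some frame.
\end{lem}

\begin{proof}
We may assume that $S$ is affinoid. By (P3), there is a formal model $\fS$ of $S$ such that the flat closure $\fW\subset\fS\times\fX$ of $|\cZ|$ has relative dimension at most $r$. Given a closed point of $\fS$, choose a frame whose center avoids the fiber of $\fW$ at that point. Since $\fW\to\fS$ is proper, the center avoids all fibers over an open neighborhood.
\end{proof}

Suppose that $S=\Sp A$ is connected and that $\cZ$ is adapted to a frame. By Lemma~\ref{lem:finite} and a dimension count, the restriction $\cZ_i$ of $\cZ$ to $S\times U_i$ is a covering over $A\langle x\rangle$. For $s\in S$ we obtain a cycle $(\cZ_i)_s$ on $U_i$, with support $|\cZ|_s\cap U_i$.

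\begin{prop}\label{prop:fibers}
The cycles $(\cZ_i)_s$ glue to an $r$-cycle $\cZ_s$ on $X$, which does not depend on the frame. Thus every family over a normal space has well defined fibers. Their degree is locally constant, and they determine the family.
\end{prop}

\begin{proof}
We must compare two charts on their overlap. They may belong to different frames. There is nothing to prove if $\dim S=0$.

Suppose that $\dim S=1$. The local ring of $A\langle x\rangle$ at the generic point of $\{s\}\times\bD^r$ is a discrete valuation ring, over which the coordinate ring of each component of $\cZ_i$ is free. Hence $(\cZ_i)_s$ is the restriction of $\sum n_W[W_s]$, where $[W_s]$ is the cycle of the scheme-theoretic fiber. This expression does not involve the chart.

In general, Lemma~\ref{lem:general} shows that the two charts give the same fibers over a dense Zariski open subset $S^\circ\subset S$. Choose an irreducible closed curve through $s$ which meets $S^\circ$, and let $S_1$ be its normalization. Pull back both coverings to $S_1$. On the overlap we obtain two cycles with the same support, whose components are flat over $S_1$. Their fibers agree at all but finitely many points of $S_1$. Two distinct components share a fiber component over only finitely many points, so the two cycles have the same multiplicities. By the case of a curve, their fibers agree at every point of $S_1$, and in particular over $s$.

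Lemma~\ref{lem:locally-adapted} now defines the fibers of an arbitrary family. The degree of $\cZ_s$ is the degree of the covering $\cZ_i$, so it is locally constant. The fibers determine the family by Lemma~\ref{lem:general}.
\end{proof}

\section{The space of cycles adapted to a frame}

Fix a frame $u$ and an integer $d\ge1$. Let $\mathcal C_u$ be the set of $r$-cycles of degree $d$ adapted to $u$. In this section we show that $\mathcal C_u$ is the set of points of an affinoid space.

\subsection{Reduction to finitely many parameters}

\begin{construction}\label{constr:coordinates}
To $Z\in\mathcal C_u$ we attach the following finitely many series in each chart:
\begin{enumerate}
\item[(a)] the coefficients of the polynomials $\chi_{y_1},\dots,\chi_{y_m}$;
\item[(b)] the traces $\Tr_Z(y^\alpha\omega)$ of the monomial forms with $\alpha_l\le d$ for all $l$.
\end{enumerate}
They lie in $\kc\langle x\rangle$, by \eqref{eq:reduction} and by Proposition~\ref{prop:traces}(2) with $A=k$. Enumerate all their Taylor coefficients as $t(Z)=(t_1(Z),t_2(Z),\dots)$.
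\end{construction}

The series (b) include the power sums $\Tr_Z(y^\alpha dx)$ for $|\alpha|\le d$. Hence $t(Z)$ determines $Z$.

\begin{thm}\label{thm:finite}
There are an integer $N$ and series $\Theta_\nu\in\kc\langle t_1,\dots,t_N\rangle$, with $\|\Theta_\nu\|\to0$, such that
\[ t_\nu(Z)=\Theta_\nu(t_1(Z),\dots,t_N(Z)) \]
for all $\nu$ and all $Z\in\mathcal C_u$.
\end{thm}

For $r=0$ there are only finitely many $t_\nu$, so we assume $r\ge1$. Let $\mathcal T$ be the $\pi$-adic completion of $\kc[t_1,t_2,\dots]$. Its elements can be evaluated on arbitrary sequences in $\kc$.

\begin{lem}\label{lem:residue-series}
For every chart $i$ and every $\psi\in\Omega^r(\fU_*)$, there is $Q\in\mathcal T$ such that $\Res^{(i)}_Z(\psi)=Q(t(Z))$ for all $Z\in\mathcal C_u$.
\end{lem}

\begin{proof}
Write $\psi=\sum c_{\gamma,\alpha,\omega}\,x^\gamma y^\alpha\omega$, where $\gamma\in\mathbb Z^r$ and the coefficients lie in $\kc$ and tend to zero. The residue of $x^\gamma y^\alpha\omega$ is either zero or a Taylor coefficient of $\Tr_Z(y^\alpha\omega)$. The relations $\chi_{y_l}(y_l)=0$ express this trace as a universal polynomial, with integer coefficients, in the series (a) and (b). Each of its Taylor coefficients is therefore an integer polynomial in the $t_\nu(Z)$. Summing over $\gamma,\alpha,\omega$ gives $Q$.
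\end{proof}

\begin{lem}\label{lem:small}
Let $M\ge1$. For all but finitely many $\nu$, there is $\Psi\in\pi^M\mathcal T$ such that $t_\nu(Z)=\Psi(t(Z))$ for all $Z\in\mathcal C_u$.
\end{lem}

\begin{proof}
Work in the $i$-th chart, and let $\varphi$ be one of the forms in (b). The coefficient of $x^\beta$ in $\Tr_Z(\varphi)$ is $\Res^{(i)}_Z(x^{-\beta-\mathbf1}\varphi)$, where $\mathbf 1=(1,\dots,1)$.

Choose $w\in\cO(\fU_{\hat\imath})$ lifting $u_i/u_j$ for some $j\ne i$. Modulo $\pi^M$, functions and forms on $\fU_*$ are obtained from those on $\fU_{\hat\imath}$ by inverting $w$. Each $x_j^{-1}$ reduces modulo $\pi$ to a multiple of $w$, so
\[ x_j^{-1}=wa_j+\pi b_j,\qquad a_j\in\cO(\fU_{\hat\imath}),\quad b_j\in\cO(\fU_*). \]
Choose $c\ge0$ such that $w^cb_j$ and $w^c\varphi$ extend to $\fU_{\hat\imath}$ modulo $\pi^M$. Expand the product $x^{-\beta-\mathbf1}$. A term that survives modulo $\pi^M$ contains fewer than $M$ factors $\pi b_j$, and all its other factors are divisible by $w$. Consequently, for $|\beta|\ge(c+1)M+c$ we have
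\[ x^{-\beta-\mathbf1}\varphi=\psi_0+\pi^M\psi_1,\qquad\psi_0\in\Omega^r(\fU_{\hat\imath}),\quad\psi_1\in\Omega^r(\fU_*). \]
This decomposition does not depend on $Z$. The residue of $\psi_0$ vanishes by Proposition~\ref{prop:residue}, and Lemma~\ref{lem:residue-series} applies to $\psi_1$. This proves the claim for the series (b).

Let $e$ be a non-leading coefficient of $\chi_{y_l}$. By Newton's identities, $d!\,e$ is an integer polynomial of degree at most $d$, without constant term, in the series $\Tr_Z(y_l^jdx)$ for $1\le j\le d$. The coefficient of $x^\beta$ in $d!\,e$ is thus an integer combination of products of Taylor coefficients of these series. Each product has a factor of order at least $|\beta|/d$. Choose $M'$ with $\pi^{M'}/d!\in\pi^M\kc$. For large $|\beta|$, the case already proved applies to that factor with $M'$ in place of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
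By Lemma~\ref{lem:small}, there are $N$ and series $\Psi_\nu\in\pi\mathcal T$ for $\nu>N$, tending to zero, such that $t_\nu(Z)=\Psi_\nu(t(Z))$ for all $Z$. Consider sequences $\Theta=(\Theta_\nu)_{\nu>N}$ in $\kc\langle t_1,\dots,t_N\rangle$, with the supremum metric. The map
\[ \Theta\longmapsto\big(\Psi_\nu(t_1,\dots,t_N,\Theta)\big)_{\nu>N} \]
is $|\pi|$-Lipschitz, so it has a unique fixed point. This fixed point satisfies $\|\Theta_\nu\|\le\|\Psi_\nu\|$.

After substituting $t_1(Z),\dots,t_N(Z)$, the same map is a contraction on sequences in $\kc$. Both $(t_\nu(Z))_{\nu>N}$ and the value of $\Theta$ are fixed by it, so they coincide. For $\nu\le N$ we set $\Theta_\nu=t_\nu$.
\end{proof}

\subsection{Limits of cycles}

Theorem~\ref{thm:finite} gives an injection
\[ \iota=(t_1,\dots,t_N)\colon\mathcal C_u\longrightarrow\bD^N. \]
The next proposition shows that its image is Zariski closed, and at the same time constructs the universal family.

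\begin{prop}\label{prop:limits}
Let $S=\Sp A$ be normal and connected, and let $g\colon S\to\bD^N$ be a morphism. Assume that $S^*=g^{-1}(\iota(\mathcal C_u))$ is Zariski dense in $S$. Then there is a family $\cZ$ of degree $d$ over $S$, adapted to $u$, such that $g(s)=\iota(\cZ_s)$ for every $s\in S$.
\end{prop}

\begin{proof}
For $s\in S^*$, let $Z_s$ be the cycle with $\iota(Z_s)=g(s)$. The functions $g^*\Theta_\nu$ are power-bounded and tend to zero. They are therefore the Taylor coefficients of series in $A^\circ\langle x\rangle$ which specialize, at each $s\in S^*$, to the series (a) and (b) of $Z_s$. An element of $A\langle x\rangle$ that vanishes at every $s\in S^*$ is zero.

\emph{Construction in a chart.} The series corresponding to the power sums satisfy the equations of $\Sym^d\bA^m$, since they do so over $S^*$. They define a covering $\cZ_i$ over $A\langle x\rangle$, with $(\cZ_i)_s=Z_s\cap U_i$ for $s\in S^*$. By density again, the polynomials $\chi_{y_l}$ of $\cZ_i$ are given by the series (a). They have coefficients in $A^\circ\langle x\rangle$, so $|\cZ_i|\subset S\times\bD^r\times\bD^m$. Each component of $|\cZ_i|$ is finite and surjective over $S\times\bD^r$, so its points over $S^*$ are Zariski dense in it. It follows that $|\cZ_i|\subset S\times U_i$.

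\emph{Gluing.} The overlap $U_{ij}=U_i\cap U_j$ is the inverse image of a Laurent domain of $\bD^r$, both under $x^{(i)}$ and under $x^{(j)}$. The same density argument therefore applies to the restrictions of $|\cZ_i|$ and $|\cZ_j|$ to $S\times U_{ij}$. They have the same points over $S^*$, so they are equal. Let $W$ be one of their components. Choose $s\in S^*$ at which the conclusion of Lemma~\ref{lem:general} holds for both $\cZ_i$ and $\cZ_j$. The fiber $W_s$ is non-empty of pure dimension $r$. The multiplicity of $W$ in either covering equals the multiplicity of $Z_s$ along $W_s$. Hence the $\cZ_i$ glue to a cycle $\cZ$ on $S\times U$.

On $|\cZ_i|$ the $y_l$ satisfy monic equations over $A^\circ\langle x\rangle$. By Lemma~\ref{lem:finite}, $|\cZ|$ is closed in $S\times X$. Thus $\cZ$ is an adapted family of degree $d$.

\emph{The fibers.} By Proposition~\ref{prop:traces}(1), the map $s\mapsto\iota(\cZ_s)$ is analytic. It agrees with $g$ on $S^*$, and hence everywhere.
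\end{proof}

\begin{cor}\label{cor:chart}
There is a seminormal affinoid space $C_u=\Sp B_u$ with set of points $\mathcal C_u$ and with the following properties.
\begin{enumerate}
\item For every normal affinoid $S$, taking fibers identifies adapted families of degree $d$ over $S$ with morphisms $S\to C_u$.
\item For every $i$ and every $f\in\cO(\fU_i)$, the Taylor coefficients of $\chi_{f,Z}$, as functions of $Z$, belong to $B_u^\circ$.
\item The algebra $\widetilde B_u$ is integral over the $\kt$-subalgebra generated by the reductions of the Taylor coefficients of the series \textup{(a)}.
\end{enumerate}
\end{cor}

\begin{proof}
Let $C^0\subset\bD^N$ be the Zariski closure of $\iota(\mathcal C_u)$. Apply Proposition~\ref{prop:limits} to the components of its normalization. This shows that $C^0=\iota(\mathcal C_u)$ and gives a family over the normalization. Let $C_u$ be the seminormalization of $C^0$.

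An adapted family over $S$ defines a morphism $S\to C^0$ by Proposition~\ref{prop:traces}(1), and this morphism lifts to $C_u$. Conversely, a morphism to $C_u$ comes from a family by Proposition~\ref{prop:limits}, and the family is unique by Proposition~\ref{prop:fibers}. This proves (1).

The functions in (2) are analytic on the normalization of $C_u$ and depend only on the cycle, so they belong to $B_u$. They are power-bounded by \eqref{eq:reduction}.

By (P2), $\widetilde B_u$ is finite over $\kt[t_1,\dots,t_N]$. On each component of the normalization, Proposition~\ref{prop:traces}(2) shows that the reduction of $t_\nu$ is integral over the subalgebra in (3). Since $\widetilde B_u$ injects into the reduction of the normalization, (3) follows.
\end{proof}

\section{Representability of $\Chow_{r,d}(X)$}

Set $\fC_u=\Spf B_u^\circ$. We glue these formal schemes and compare the special fiber of the result with the space of Chow forms.

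\begin{lem}\label{lem:open}
For $Z\in\mathcal C_u$, the cycle $\spc(Z)$ depends only on the specialization of $Z$ in $\fC_u$. For every frame $u'$, the set $\mathcal C_u\cap\mathcal C_{u'}$ is the generic fiber of an open formal subscheme $\fC_{uu'}\subset\fC_u$.
\end{lem}

\begin{proof}
By \eqref{eq:reduction} and Corollary~\ref{cor:chart}(2), the polynomials $\chi_{\widetilde f,\spc(Z)}$ depend only on the specialization of $Z$ in $\fC_u$. They determine $\spc(Z)$. Indeed, $\widetilde f$ vanishes on the support if and only if its characteristic polynomial is $T^d$. If $\widetilde f$ vanishes on exactly one component, the order of its characteristic polynomial at $T=0$ determines the multiplicity of that component.

Let $\Sp A$ be the normalization of $C_u$, and let $\fW\subset\Spf A^\circ\times\fX$ be the flat closure of the support of the universal family. Intersect $\fW_{\kt}$ with the inverse image of the center of $u'$, and project to $\Spec\widetilde B_u$. The image is closed, by properness and (P2). By (P1) and the first claim, a cycle specializes into this image if and only if it is not adapted to $u'$.
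\end{proof}

\begin{thm}\label{thm:chow}
There is a unique seminormal rigid space $\Chow_{r,d}(X)$ whose points are the $r$-cycles of degree $d$ on $X$ and which represents families of such cycles over normal rigid spaces. It is proper. It has a formal model $\fC$ with a finite morphism
\[ \Phi\colon\fC_{\kt}\longrightarrow\mathbf P \]
to the projective space of forms of multidegree $(d,\dots,d)$ in $v_0,\dots,v_r$. This morphism sends the specialization of $Z$ to the Chow form of $\spc(Z)$.
\end{thm}

\begin{proof}
\emph{Gluing.} Let $V$ be the generic fiber of an affine open subscheme of $\fC_{uu'}$. The universal family over the normalization of $V$ is adapted to $u'$, so it defines a morphism to $C_{u'}$. This morphism is constant on the fibers of the normalization, and therefore descends to the seminormal space $V$. Passing to power-bounded elements gives $\Spf\cO(V)^\circ\to\fC_{u'}$. We obtain morphisms $\fC_{uu'}\to\fC_{u'u}$ which induce the identity on the set of cycles. They are consequently isomorphisms and satisfy the cocycle condition. Let $\fC$ be the resulting formal scheme, and let $\Chow_{r,d}(X)$ be its generic fiber.

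\emph{The universal property.} Every cycle is adapted to some frame, so the points are as stated. A family over a normal space defines a morphism by Lemma~\ref{lem:locally-adapted} and Corollary~\ref{cor:chart}(1). Conversely, a morphism defines families locally on its source, and these glue because families are determined by their fibers. Uniqueness follows by applying the universal property to normalizations and descending as above.

\emph{The map $\Phi$ is a morphism.} By Lemma~\ref{lem:open}, $\Phi$ is well defined on closed points. Write $F_c$ for the Chow form attached to a closed point $c$, and abbreviate $F_c(u_0,\dots,u_r)$ to $F_c(u)$. Then $\fC_u$ is the locus where $F_c(u)\ne0$. Suppose that a tuple $v$ differs from $(u_0,\dots,u_r)$ in one entry. By \eqref{eq:poisson} with $b=0$ and Corollary~\ref{cor:chart}(2), the function $c\mapsto F_c(v)/F_c(u)$ is regular on the special fiber of $\fC_u$.

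Now fix a closed point $c_0\in\fC_u$. For $v$ in a dense open subset of the space of tuples, $F_{c_0}$ is non-zero at all the intermediate tuples
\[ (v_0,\dots,v_j,u_{j+1},\dots,u_r),\qquad0\le j\le r. \]
Each of them is linearly independent, so it lifts and extends to a frame whose chart contains $c_0$. Hence $F_c(v)/F_c(u)$ is a product of $r+1$ functions that are regular near $c_0$. Evaluations at such tuples $v$ span the dual of the space of forms. Thus $\Phi$ is a morphism.

\emph{The map $\Phi$ is finite.} The affine open subsets $\{F(u)\ne0\}$ cover $\mathbf P$, and their inverse images are the affine schemes $\Spec\widetilde B_u$. Apply \eqref{eq:poisson} in the $i$-th chart with $\ell=Tu_i-u_{r+l}$. It shows that the reductions of the Taylor coefficients of $\chi_{y_l}$ are pulled back from $\{F(u)\ne0\}$. By Corollary~\ref{cor:chart}(3), the finitely generated $\kt$-algebra $\widetilde B_u$ is integral over them. Hence $\Phi$ is finite.

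It follows that $\fC_{\kt}$ is projective. Therefore $\fC$ is proper, and so is its generic fiber by (P1).
\end{proof}

The notion of a family does not involve $\fX$. Its fibers do not either: they are given by Lemma~\ref{lem:general} at general points, and by scheme-theoretic limits along curves elsewhere. Hence the space $\Chow_r(X)=\coprod_{d\ge1}\Chow_{r,d}(X)$ depends only on $X$.

\begin{cor}\label{cor:loci}
The incidence set $\{(Z,x):x\in|Z|\}$ is a closed analytic subset of $\Chow_{r,d}(X)\times X$. The integral cycles form a Zariski open subset of $\Chow_{r,d}(X)$.
\end{cor}

\begin{proof}
The incidence set is the image, under a finite map, of the support of the universal family over the normalization. For $d=d'+d''$, addition of families defines a morphism from the product of the normalizations of $\Chow_{r,d'}(X)$ and $\Chow_{r,d''}(X)$ to $\Chow_{r,d}(X)$. Its source is proper. The non-integral cycles form the union of the images of these morphisms.
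\end{proof}

\begin{cor}\label{cor:images}
Let $f\colon X\to Y$ be a surjective morphism of irreducible proper rigid spaces, all of whose fibers have dimension $r$. If $X$ has projective reduction and $Y$ is normal, then $Y$ has projective reduction.
\end{cor}

\begin{proof}
The graph of $f$ is a family of $r$-cycles over $Y$, of some degree $d$. Its fibers have disjoint supports, so the morphism $h\colon Y\to\Chow_{r,d}(X)$ is injective. It is proper, hence finite. By (P2), the formal schemes $\Spf\cO(h^{-1}C_u)^\circ$ glue to a formal model of $Y$ whose special fiber is finite over $\fC_{\kt}$.
\end{proof}

\section{An algebraicity criterion}

With the cycle space available, we can follow Campana's method \cite{Cam80,Cam81}, which parametrizes the cycles through a point by their jets at that point.

We use the Baire property: in a rigid space, a countable intersection of dense Zariski open subsets is dense. It holds because the points of an affinoid space form a complete metric space. A morphism $g$ from an irreducible proper space $Y$ to a separated space is \emph{generically finite} if $\dim g(Y)=\dim Y$. Equivalently, some point of $Y$ is isolated in its fiber.

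\begin{lem}\label{lem:moishezon}
An irreducible proper space $Y$ is Moishezon if and only if there are an irreducible proper space $Y'$, a surjection $p\colon Y'\to Y$ and a generically finite morphism $g\colon Y'\to\bP^a$. In that case $p$ can be chosen generically finite. In particular, the image of a Moishezon space in a proper space is Moishezon.
\end{lem}

\begin{proof}
Given $\dim Y$ algebraically independent meromorphic functions, blow up their indeterminacy. This gives a morphism to $(\bP^1)^{\dim Y}$. Its image is algebraic by GAGA, so it is surjective, and hence generically finite.

Conversely, suppose that $p$ and $g$ are given, with $e=\dim Y'-\dim Y>0$. Choose a point $y$ which is isolated in its $g$-fiber and at which the $p$-fiber has dimension $e$. Choose a hyperplane through $g(y)$ that does not contain the image of any component of this $p$-fiber through $y$. A component through $y$ of its inverse image has dimension $\dim Y'-1$, and has fiber dimension $e-1$ at $y$. It thus still surjects onto $Y$, and $g$ is generically finite on it. By induction we may assume $e=0$.

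Let $f$ be a meromorphic function on $Y'$, with ideal of denominators $\mathcal I$. The inclusion and multiplication by $f$ give two maps $p_*\mathcal I\to p_*\cO_{Y'}$ of coherent sheaves, and the first is generically an isomorphism. The characteristic polynomial of $f$ therefore has meromorphic coefficients on $Y$. So the meromorphic functions on $Y'$ are algebraic over those on $Y$, and $g$ supplies $\dim Y$ independent ones.
\end{proof}

We write $\Gr_q(\cF)$ for the relative Grassmannian of locally free quotients of rank $q$ of a coherent sheaf $\cF$.

\begin{lem}\label{lem:grass}
Let $f\colon T\to Y$ be a surjective morphism of irreducible proper spaces, with $Y$ Moishezon. Let $\cF$ be a coherent sheaf on $Y$, and let $f^*\cF\to\cG$ be a surjection of coherent sheaves. Let $T^\circ$ be the dense Zariski open subset where $\cG$ is locally free, say of rank $q$. If some point is isolated in its fiber under the classifying map $T^\circ\to\Gr_q(\cF)$, then $T$ is Moishezon.
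\end{lem}

\begin{proof}
Let $T'$ be the irreducible component of $\Gr_q(\cG)$ containing $T^\circ$. The classifying map extends to a generically finite morphism $T'\to\Gr_q(\cF)\subset\bP(\Lambda^q\cF)$. Choose generically finite maps $p\colon Y'\to Y$ and $g\colon Y'\to\bP^a$ as in Lemma~\ref{lem:moishezon}. Let $T''$ be a component of $T'\times_YY'$ which surjects onto $T'$. It surjects onto $Y'$, and its map to $\bP(\mathcal E)$ is generically finite, where $\mathcal E=p^*\Lambda^q\cF$.

By GAGA, $(g_*\mathcal E)(b)$ is globally generated for large $b$. Hence finitely many sections of $\mathcal E\otimes g^*\cO(b)$ generate this sheaf over a dense Zariski open subset $Y^\circ\subset Y'$ on which $g$ is quasi-finite. They give sections of a line bundle on $T''$, and over $Y^\circ$ they embed $\bP(\mathcal E)$ in some $Y^\circ\times\bP^c$. Blow up their base ideal on $T''$. Together with $g$, they define a generically finite morphism from this blow-up to $\bP^a\times\bP^c$. Lemma~\ref{lem:moishezon} concludes the proof.
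\end{proof}

Taking $\cF=\cO_Y$ and $\cG=\cO_T$, we see that a generically finite cover of a Moishezon space is Moishezon.

\begin{prop}\label{prop:pointed}
Let $Y$ be Moishezon and let $\sigma\colon Y\to X$ be a morphism. Let $T\subset Y\times\Chow_{r,d}(X)$ be an irreducible closed subspace which surjects onto $Y$. Assume that $\sigma(y)\in|Z|$ for all $(y,Z)\in T$, and that $Z$ is integral for some $(y,Z)\in T$.
\begin{enumerate}
\item The space $T$ is Moishezon.
\item Let $I\subset T\times X$ be the incidence space. If $r=1$, every irreducible closed subspace $T_1\subset I$ which surjects onto $T$ is Moishezon.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\cF_j$ be the structure sheaf of the $j$-th infinitesimal neighborhood of the graph of $\sigma$ in $Y\times X$, viewed as a coherent sheaf on $Y$. Let $\cG_j$ be the analogous sheaf on $T$ for the section of $I\to T$ defined by $\sigma$. It is a quotient of the pullback of $\cF_j$. Choose a decreasing sequence of dense Zariski open subsets $T^{(j)}\subset T$ on which the cycle is integral and $\cG_j$ is locally free. Let $\gamma_j$ be the classifying map on $T^{(j)}$. Choose $t\in\bigcap_jT^{(j)}$, and let $E_j\subset T^{(j)}$ be the fiber of $\gamma_j$ through $t$.

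Suppose that $t'\in\bigcap_jE_j$. Then $t$ and $t'$ lie over the same point $y$, and the fibers $I_t$ and $I_{t'}$ have the same completion at $\sigma(y)$. The corresponding integral cycles thus have the same germ, so they are equal. Hence $\bigcap_jE_j=\{t\}$.

As in the proof of Lemma~\ref{lem:grass}, $\gamma_j$ extends to a proper modification of $T$. So $E_j$ is the intersection of $T^{(j)}$ with a closed analytic subset of $T$. The Zariski closures of the $E_j$ decrease, and therefore stabilize to some $E$. For large $j$, the set $E_j$ is dense and Zariski open in $E$. The Baire property gives $E=\{t\}$, and Lemma~\ref{lem:grass} applies.

(2) If $\dim T_1=\dim T$, then $T_1$ is a generically finite cover of $T$. Otherwise $\dim T_1=\dim T+1$. In that case $T_1$ contains the whole fiber of $I$ over each point where the cycle is integral, and so it contains the section defined by $\sigma$. Let $T_2\to T_1$ be the blow-up of this section, with exceptional divisor $D$, and let $f\colon T_2\to T$ be the projection. Choose a non-empty affinoid open $V\subset T$ over which $f$ has one-dimensional fibers and $D$ is finite and surjective.

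Over $V$, the maps $R^1f_*\cO((j-1)D)\to R^1f_*\cO(jD)$ are surjective. By noetherianity they are bijective for large $j$. Then $f_*\cO(jD)\to f_*\cO_D(jD)$ is surjective, so $f^*f_*\cO(jD)\to\cO(jD)$ is surjective over $V$. The resulting map to $\bP(f_*\cO(jD))$ is non-constant on each component of a fiber that meets $D$, because the canonical section vanishes on that component at a point but not identically. Lemma~\ref{lem:grass}, applied to $\cF=f_*\cO(jD)$ and to the image $\cG$ of $f^*\cF$ in $\cO(jD)$, shows that $T_2$ is Moishezon. So is its image $T_1$.
\end{proof}

\begin{thm}\label{thm:campana}
Let $X$ be an irreducible proper rigid space of positive dimension with projective reduction. The following are equivalent.
\begin{enumerate}
\item $X$ is Moishezon.
\item There is a dense Zariski open subset of $X$ any two points of which lie on an irreducible proper curve in $X$.
\item There is a point $x_0\in X$ such that the points joined to $x_0$ by a chain of proper curves are not contained in a countable union of closed analytic subsets different from $X$.
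\end{enumerate}
\end{thm}

\begin{proof}
Assume (1), and choose generically finite maps $p\colon Y'\to X$ and $g\colon Y'\to\bP^a$ as in Lemma~\ref{lem:moishezon}. Let $Y'\to G$ be the Stein factorization of $g$. By GAGA, $G$ is an irreducible projective variety, and $Y'\to G$ is bijective over a dense Zariski open subset $G^\circ$. Any two points of $G^\circ$ lie on an irreducible curve in $G$. The images in $X$ of the strict transforms of these curves give (2). The Baire property shows that (2) implies (3).

Assume (3). For a finite sequence $d_1,\dots,d_e$, consider the set of chains
\[ (Z_1,x_1,\dots,Z_e,x_e)\in\prod_{i=1}^e\big(\Chow_{1,d_i}(X)\times X\big),\qquad x_{i-1},x_i\in|Z_i|. \]
By Theorem~\ref{thm:chow} and Corollary~\ref{cor:loci}, it is a proper rigid space. As the sequence varies, these spaces have countably many irreducible components, and each component has closed image in $X$ under $x_e$. By (3), some component $T$ contains a chain of integral curves and is mapped onto $X$ by $x_e$.

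Let $Y_i$ be the image of $T$ under the projection to $(Z_1,x_1,\dots,Z_i,x_i)$, and let $Y'_i$ be its image under the projection to $(Z_1,x_1,\dots,x_{i-1},Z_i)$. The space $Y_0$ is a point. Suppose that $Y_{i-1}$ is Moishezon, and apply Proposition~\ref{prop:pointed} with $\sigma=x_{i-1}$. Part (1) shows that $Y'_i$ is Moishezon, and part (2) shows that $Y_i$ is Moishezon. By induction $T=Y_e$ is Moishezon, and so is its image $X$.
\end{proof}

\end{document}
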